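\documentclass[10pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}

\title{\Large\bf Non-jumps below $1/4$ for $3$-graphs and at $3/32$ for $4$-graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for some $\varepsilon>0$, every number in $[1/4-\varepsilon,1/4)$ is a non-jump for $3$-uniform hypergraphs. The smallest non-jump previously known was $4/9$, which Liu and Mubayi conjectured to be the smallest of all. We also prove that $4!/4^4=3/32$ is a non-jump for $4$-uniform hypergraphs, which is best possible. Erd\H{o}s conjectured that $r!/r^r$ is a jump for $r$-graphs, and Gu recently disproved this for $r\ge5$. Only the case $r=3$ now remains open.
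\end{abstract}

\section{Introduction}\label{sec:intro}

An $r$-graph $H$ is a family of $r$-element subsets, called edges, of a finite set $V(H)$. For a non-empty family $\mathcal F$ of $r$-graphs, $\ex(n,\mathcal F)$ denotes the largest size of an $n$-vertex $r$-graph containing no member of $\mathcal F$, and
\[
        \pi(\mathcal F)\coloneqq\lim_{n\to\infty}\frac{\ex(n,\mathcal F)}{\binom nr}
\]
is its \emph{Tur\'an density}. We write $\Pi^{(r)}_\infty$ for the set of values of $\pi(\mathcal F)$, where $\mathcal F$ may be infinite. We say that $\alpha\in[0,1)$ is a \emph{jump} for $r$-graphs if some interval $(\alpha,\alpha+c)$ with $c>0$ is disjoint from $\Pi^{(r)}_\infty$, and a \emph{non-jump} if there is no such interval.

By the Erd\H{o}s--Stone theorem~\cite{ES}, graphs have no non-jumps. Erd\H{o}s~\cite{Erdos} showed that all numbers in $[0,r!/r^r)$ are jumps for $r$-graphs. He conjectured that the same is true of every number in $[0,1)$, and he singled out $r!/r^r$ as a separate problem. The general conjecture was refuted by Frankl and R\"odl~\cite{FR}. In the other direction, Baber and Talbot~\cite{BT} showed that $[0.2299,0.2316)$ and $[0.2871,8/27)$ consist of jumps for $3$-graphs.

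The smallest known non-jump for $3$-graphs was lowered to $5/9$ by Frankl, Peng, R\"odl and Talbot~\cite{FPRT}, to $12/25$ by Yan and Peng~\cite{YP}, to $0.4552\ldots$ by Shaw~\cite{Shaw}, and to $4/9$ by Liu and Mubayi~\cite{LM}. The last value is the Lagrangian of the $ABB$ pattern, on which these constructions rely. Liu and Mubayi conjectured that the non-jumps for $3$-graphs are exactly the numbers in $[4/9,1)$. Liu and Pikhurko~\cite{LP} then found the first interval of non-jumps, and Li and Liu~\cite{LL} proved that $[4/9,1)\subseteq\Pi^{(3)}_\infty$, which is one half of the conjecture. We show that the other half is false.

\begin{theorem}\label{thm:three}
There is $\varepsilon>0$ such that $[1/4-\varepsilon,1/4]\subseteq\Pi^{(3)}_\infty$. In particular, every number in $[1/4-\varepsilon,1/4)$ is a non-jump for $3$-graphs.
\end{theorem}

These non-jumps lie below the second interval of Baber and Talbot. Hence no threshold separates the jumps for $3$-graphs from the non-jumps.

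More is known in higher uniformities. Gu~\cite{Gu} proved that $r!/r^r$ is a non-jump for every $r\ge5$, and Gillott and Shaw~\cite{GS} used this to obtain long intervals of non-jumps for large $r$. Li, Liu and Mubayi (see~\cite{LL}) proved that $[r!/r^r,1)\subseteq\Pi^{(r)}_\infty$ for all large $r$. These results leave the problem of Erd\H{o}s open for $r=3$ and $r=4$. We settle the second case.

\begin{theorem}\label{thm:four}
The number $4!/4^4=3/32$ is a non-jump for $4$-graphs. It is therefore the smallest non-jump for $4$-graphs.
\end{theorem}

By the lifting theorem of Peng~\cite{Peng}, Theorem~\ref{thm:four} implies that $r!/r^r$ is a non-jump for all $r\ge4$, so it also gives Gu's theorem. We do not decide whether $2/9$ is a jump for $3$-graphs.

For Theorem~\ref{thm:three} we substitute Paley tournaments into one another along a binary tree and take the cyclic triangles. Each node of the tree has an optional edge, which should change the Lagrangian only slightly when the node is deep. The difficulty is that an optimal weighting may move all the weight of a node into one of its descendants. We prevent this by deleting a few edges between consecutive levels. The effects of the optional edges at successive depths then overlap and fill an interval. Recursive constructions of Tur\'an densities were studied by Pikhurko~\cite{Pikhurko}, and overlapping scales were used to fill an interval by Liu and Pikhurko~\cite{LP}.

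For Theorem~\ref{thm:four} we build a $4$-graph whose Lagrangian is exactly $3/32$, as certified by a sum of squares, and we add a single edge. If the new edge has positive weight, then the squares can all be small only when every vertex of a long cycle has positive weight. Breaking the cycle returns the Lagrangian to $3/32$. This scheme is a form of the local--global method of Frankl and R\"odl~\cite{FR}. We believe that a long cycle plays the same role in Gu's construction, which is the closest earlier work and whose result we quote from~\cite{GS}. Our contribution is the $4$-uniform construction and its analysis.

Section~\ref{sec:prelim} collects facts about Lagrangians and tournaments. Section~\ref{sec:local} proves one estimate for each theorem, and Sections~\ref{sec:three} and~\ref{sec:four} give the two constructions. Section~\ref{sec:remarks} discusses what is left open. Two elementary calculations are deferred to the Appendix.

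\section{Preliminaries}\label{sec:prelim}

For an $r$-graph $H$ and non-negative weights $\bx=(x_v)_{v\in V(H)}$, put
\[
        p_H(\bx)\coloneqq r!\sum_{e\in H}\prod_{v\in e}x_v.
\]
The \emph{(normalized) Lagrangian} $\lambda(H)$ is the maximum of $p_H$ over probability vectors. A probability vector attaining it is \emph{optimal}. We pass from Lagrangians to Tur\'an densities by the following theorem; see also Brown and Simonovits~\cite{BS}.

\begin{theorem}[\cite{Pikhurko}]\label{thm:closure}
Let $r\ge3$. Every number in $[0,1)$ that is the Lagrangian of an $r$-graph, or a limit of such Lagrangians, belongs to $\Pi^{(r)}_\infty$.
\end{theorem}

The \emph{deficit} of a probability vector $\bx$ on a $3$-graph $H$ is
\[
        \phi_H(\bx)\coloneqq1-4p_H(\bx).
\]
We identify a tournament on $[N]$ with the skew-symmetric matrix $T$ in which $T_{ij}=1$ whenever $i\to j$. Let $\cyc(T)$ be the $3$-graph of its cyclic triangles, and put
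\[
        R_T(\bz)\coloneqq\sum_{i}z_i\,(T\bz)_i^2 .
\]
Given vertex-disjoint $3$-graphs $H_1,\dots,H_N$, called \emph{blocks}, let $T[H_1,\dots,H_N]$ consist of the edges of the blocks and all triples that meet three blocks whose indices form a cyclic triangle. A probability vector $\bx$ on this $3$-graph is described by its \emph{block weights} $z_i\coloneqq\sum_{v\in V(H_i)}x_v$ and its \emph{conditional distributions} $\bx^i\coloneqq(x_v/z_i)_{v\in V(H_i)}$. When $z_i=0$, we let $\bx^i$ be an arbitrary probability vector.

The next identity is a weighted form of the classical count of cyclic triangles~\cite{KB}. It is proved in the Appendix.

\begin{lemma}\label{lem:identity}
If $H=T[H_1,\dots,H_N]$, then $\phi_H(\bx)=\sum_i z_i^3\,\phi_{H_i}(\bx^i)+3R_T(\bz)$. In particular,
\[
        \phi_{\cyc(T)}(\bz)=\sum_iz_i^3+3R_T(\bz)\ge N^{-2}.
\]
\end{lemma}

For a prime $N\equiv3\pmod4$, the \emph{Paley tournament} $T_N$ has an arc $i\to j$ when $j-i$ is a non-zero square modulo $N$. We use the standard facts that every arc lies in $(N+1)/4$ cyclic triangles, that $T_N\one=0$, and that $T_N^2=J-NI$, where $J$ is the all-one matrix. Consequently, if the coordinates of $\by$ sum to zero, then
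\begin{equation}\label{eq:paley}
        T_N^2\by=-N\by
        \qquad\text{and}\qquad
        \|T_N\by\|_2=\sqrt N\,\|\by\|_2 .
\end{equation}

\section{The local Lagrangian estimates}\label{sec:local}

\subsection{Stability in Paley tournaments}

The first estimate determines the weights of a few vertices of $T_N$, even though their cubes are left out of the deficit. We only need to know beforehand that these weights are small.

\begin{lemma}\label{lem:stable}
There is an absolute constant $\delta>0$ with the following property. Let $N\ge1/\delta$ be a prime with $N\equiv3\pmod4$, and let $M$ be a set of at most five vertices of $T=T_N$. Suppose that a probability vector $\bz$ satisfies $z_j\le\delta$ for all $j\in M$, and that
\[
        \sum_{i\notin M}z_i^3+3R_T(\bz)\le N^{-2}+\delta N^{-5/2}.
\]
Then $|Nz_j-1|\le1/20$ for all $j\in M$.
\end{lemma}

\begin{proof}
Asymptotic notation refers to $\delta\to0$, which forces $N\to\infty$, and is uniform in $N$, $M$ and $\bz$. Put
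\[
        y_i\coloneqq z_i-\frac1N,\qquad
        \mu\coloneqq\sum_{j\in M}|y_j|,\qquad
        \sigma\coloneqq\Big(\sum_{i\notin M}y_i^2\Big)^{1/2},\qquad
        R\coloneqq R_T(\bz).
\]
Then $\mu=o(1)$, and it suffices to prove that $\mu=o(1/N)$.

We have $z_i^3=N^{-3}+3N^{-2}y_i+y_i^2(z_i+2/N)$ and $\sum_{i\notin M}y_i\ge-\mu$. Hence
\[
        \sum_{i\notin M}z_i^3\ge N^{-2}-5N^{-3}-3\mu N^{-2}+\frac{2\sigma^2}N .
\]
The hypothesis now gives $2\sigma^2/N+3R\le3\mu N^{-2}+o(N^{-5/2})$, and therefore
\begin{equation}\label{eq:small}
        \sqrt R=o(1/N),\qquad
        \sqrt N\sigma=o(1),\qquad
        \sqrt N\sigma^2=o(\mu+1/N).
\end{equation}

Fix $j\in M$. Since $T\bz=T\by$, the first identity in~\eqref{eq:paley} gives
\[
        \sum_iT_{ji}\,z_i\,(T\bz)_i=-y_j+\sum_iT_{ji}\,y_i\,(T\by)_i .
\]
By the Cauchy--Schwarz inequality, the left side has absolute value at most $\sqrt R$. In the sum on the right, the terms with $i\in M$ have total absolute value at most $\mu\|\by\|_1\le\mu(\mu+\sqrt N\sigma)$. The other terms have total absolute value at most $\sigma\|T\by\|_2\le\sqrt N\sigma(\sigma+\mu)$. By~\eqref{eq:small},
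\[
        |y_j|\le\sqrt R+\sqrt N\sigma^2+\mu\big(\mu+2\sqrt N\sigma\big)=o(\mu+1/N).
\]
Summing over $j\in M$ gives $\mu=o(\mu+1/N)$, so $\mu=o(1/N)$.
\end{proof}

\subsection{An inequality on a broken cycle}

The second estimate will pay for the extra edge in the $4$-uniform construction. It uses the following fact, which is proved in the Appendix. Write $x_+\coloneqq\max\{x,0\}$.

\begin{lemma}\label{lem:potential}
Let $\psi(x)\coloneqq\frac12\big(1-(1-x)_+^2\big)$. Then $x(1-y)^2\ge\psi(x)-\psi(y)$ for all $x,y\ge0$.
\end{lemma}

\begin{proposition}\label{prop:cycle}
Let $n\ge3$, and let $c_i,d_i$ $(i\in\mathbb Z_n)$ be non-negative numbers, at least one of which is zero. Put $C\coloneqq\sum_ic_i$ and $D\coloneqq\sum_id_i$. Suppose that
\[
        t\ge0,\qquad \alpha=\frac{1+t-D}2,\qquad \beta\ge\frac{1-C}2,
\]
and put $g_i\coloneqq|\alpha|+|\alpha-1+d_i|$. Then
\[
        \Psi\coloneqq4\alpha^2\beta^2
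        +4\sum_id_i\Big((\beta+c_i)^2+t(\beta+c_i+c_{i+1}-1)^2\Big)
        +\sum_ic_ig_i^2\ \ge\ \frac14 .
\]
\end{proposition}

\begin{proof}
Let $m\coloneqq\max_id_i$. We shall use the two bounds
\begin{equation}\label{eq:g}
        g_i\ge|1-d_i|,
        \qquad
        g_i\ge\frac\alpha3+(1-d_i-\alpha)=\frac{2-t}3+\frac D3-d_i,
\end{equation}
and the inequality
\begin{equation}\label{eq:quad}
        xs^2+y(1-s)\ge y-\frac{y^2}{4x}\qquad(x>0,\ y,s\in\mathbb R).
\end{equation}

\medskip\noindent\emph{Case 1: $m\le4/9$.}
Here $g_i\ge1-m\ge5/9$ for all $i$. If $C\ge1$, then $\Psi\ge25/81>1/4$. So let $s\coloneqq1-C>0$, and note that $\beta+c_i\ge\beta\ge s/2$. We have $\alpha^2+D\ge(1+m)^2/4$. Indeed, this is clear if $D>1$, and otherwise $\alpha^2+D\ge(1-D)^2/4+D=(1+D)^2/4$. Hence
\[
        \Psi\ge4\beta^2(\alpha^2+D)+C(1-m)^2\ge\frac{(1+m)^2}4s^2+(1-m)^2(1-s).
\]
If $m\le1/4$, this is at least $s^2/4+(1-s)/2\ge1/4$. If $m\ge1/4$, then~\eqref{eq:quad} bounds it below by $4m(1-m)^2/(1+m)^2$. This function has logarithmic derivative $1/m-4/(1-m^2)<0$ on $[1/4,4/9]$, and its value at $4/9$ is $400/1521>1/4$.

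\medskip\noindent\emph{Case 2: $m>4/9$ and $t<1/3$.}
Choose two indices carrying the two largest values of $d_i$, and let $I$ consist of those among them with $d_i>4/9$. Then $1\le|I|\le2$. Every $i\notin I$ has $d_i\le4/9$ or $d_i\le D/3$, and in both cases~\eqref{eq:g} gives $g_i\ge5/9$.

Put $s\coloneqq1-\sum_{i\notin I}c_i$. If $s\le0$, then again $\Psi\ge25/81$. Otherwise choose $j\in I$ with $c_j$ largest. Then $C\le1-s+2c_j$, so $\beta+c_j\ge s/2$. By~\eqref{eq:quad},
\[
        \Psi\ge4d_j(\beta+c_j)^2+\sum_{i\notin I}c_ig_i^2
        \ge\frac49s^2+\frac{25}{81}(1-s)\ge\frac{2975}{11664}>\frac14 .
\]

\medskip\noindent\emph{Case 3: $m>4/9$ and $t\ge1/3$.}
For real $x,y$ we have $x^2+t(x+y)^2\ge\frac t{1+t}y^2\ge y^2/4$. Together with~\eqref{eq:g}, this gives
\[
        \Psi\ge\sum_id_i(1-c_{i+1})^2+\sum_ic_i(1-d_i)^2 .
\]
The right side is the sum of $x(1-y)^2$ over all consecutive terms $x,y$ of the cyclic sequence $c_0,d_0,c_1,d_1,\dots$. Start at a term equal to $m$, and follow the sequence until the first zero. Along this path the bounds of Lemma~\ref{lem:potential} telescope, so
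\[
        \Psi\ge\psi(m)-\psi(0)\ge\psi(4/9)=\frac{28}{81}>\frac14 .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:three}}\label{sec:three}

\subsection{The construction}

We use three primes $q,k,\ell$, all congruent to $3$ modulo $4$. First take $q$ large. Next take $k$ with $q^{7/9}\le k\le2q^{7/9}$, which is possible by the prime number theorem for arithmetic progressions. Finally take $\ell$ large in terms of $q$. The exponent $7/9$ is chosen so that, as $q\to\infty$,
\begin{equation}\label{eq:scales}
        k=o(q),\qquad q^{-2}=o(k^{-5/2}),\qquad k^{-2}q^{-1}=o(q^{-5/2}).
\end{equation}
For $N\in\{q,\ell\}$, label the vertices of $T_N$ by $[N]$ so that $\{1,3,4\}$ and $\{2,3,4\}$ are cyclic triangles.

Let $H$ be a $3$-graph with a distinguished set of vertices, called its \emph{core}. To define $\Gamma_N(H)$, begin with $T_N[H_1,\dots,H_N]$, where
\begin{enumerate}[label=(\roman*)]
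\item $H_1$ and $H_2$ are copies of $H$;
\item $H_3$ and $H_4$ are copies of $\cyc(T_k)$, each with one \emph{marked} vertex;
\item $H_5$ has three vertices and no edge, and its vertex set is the \emph{optional triple};
\item $H_i$ is a single vertex for $i\ge6$.
\end{enumerate}
Then delete every edge formed by the two marked vertices and a vertex in the core of $H_1$ or of $H_2$. The core of $\Gamma_N(H)$ is $V(H_1)\cup V(H_2)$.

Let $F_0$ be a single vertex with empty core, and define
\[
        F_{j+1}\coloneqq\Gamma_q(F_j),\qquad G_n\coloneqq\Gamma_\ell(F_n).
\]
We call $G_n$ the \emph{cell of depth $0$}. For $1\le j\le n$, the $2^j$ copies of $F_{n+1-j}$ used in the recursion are the \emph{cells of depth $j$}. Each cell has its own optional triple. For a set $S$ of optional triples, let $G_n(S)\coloneqq G_n\cup S$. Cells and blocks are regarded as induced subgraphs of $G_n(S)$.

Consider a probability vector on a cell $W$ built on $T=T_N$. Let $z_i$ be its block weights, and let $\phi_i$ be the deficit of its conditional distribution on block $i$. Let $m_3,m_4$ be the conditional weights of the marked vertices of blocks $3,4$, and let $s_1,s_2$ be the conditional weights of the cores of blocks $1,2$. Lemma~\ref{lem:identity}, corrected for the deleted edges, gives
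\begin{equation}\label{eq:cell}
        \phi_W=\sum_iz_i^3\phi_i+3R_T(\bz)+24z_3z_4m_3m_4(z_1s_1+z_2s_2).
\end{equation}
Here
\begin{equation}\label{eq:blocks}
        \phi_1,\phi_2\ge0,\qquad
        \phi_3,\phi_4,\phi_5\ge k^{-2},\qquad
        \phi_i=1\quad(i\ge6).
\end{equation}
The first bound follows from~\eqref{eq:cell} by induction, starting from the deepest cells. The second follows from Lemma~\ref{lem:identity} and from $\phi_5\ge1-4\cdot\frac29=\frac19$. In particular, $\lambda(G_n(S))\le1/4$.

A \emph{flat} vector on $W$ gives weight $1/N$ to one vertex of each block, avoiding the marked vertices of blocks $3$ and $4$. It has deficit $N^{-2}$ and gives weight $2/N$ to the core of $W$.

\subsection{The optimal weights}

We first need a lower bound on deficits that does not depend on $n$, $S$ or $\ell$.

\begin{lemma}\label{lem:gap}
Every probability vector on a cell of positive depth has deficit at least $\gamma\coloneqq(512k^2q^2)^{-1}$.
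\end{lemma}

\begin{proof}
A single vertex has deficit $1$, so by induction we may assume that $\phi_1,\phi_2\ge\gamma$ in~\eqref{eq:cell}. Suppose that $z_1\ge z_2$, the other case being the same, and put $t\coloneqq1-z_1-z_2$.

If $t\ge1/8$, then $\phi_W\ge k^{-2}\sum_{i\ge3}z_i^3\ge k^{-2}t^3q^{-2}\ge\gamma$. If $z_1\ge3/4$, then $|(T\bz)_i|\ge1/2$ for every $i\ne1$, so
\[
        \phi_W\ge\gamma z_1^3+\tfrac34(1-z_1)\ge\gamma+\big(\tfrac34-3\gamma\big)(1-z_1)\ge\gamma .
\]
In the remaining case $z_2>1/8$ and $z_1>7/16$. Then $|(T\bz)_2|\ge z_1-t>5/16$, and $\phi_W\ge3z_2(T\bz)_2^2>\gamma$.
\end{proof}

Given a probability vector on $G_n(S)$, call a cell built on $T_N$ \emph{balanced} if it has positive weight and, after this weight is normalized to $1$, its block weights satisfy $|Nz_i-1|\le1/20$ for $1\le i\le5$.

\begin{proposition}\label{prop:balanced}
For every $n\ge1$, every $S$, and every optimal vector of $G_n(S)$, all cells are balanced.
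\end{proposition}

\begin{proof}
We use induction on the depth. An optimal vector has deficit at most $\ell^{-2}$, the deficit of a flat vector. By~\eqref{eq:cell}, \eqref{eq:blocks} and Lemma~\ref{lem:gap}, the block weights at depth $0$ satisfy
\[
        \gamma z_i^3\le\ell^{-2}\quad(i\le5),
        \qquad
        \sum_{i\ge6}z_i^3+3R_{T_\ell}(\bz)\le\ell^{-2}.
\]
Since $\ell$ is large in terms of $\gamma$, Lemma~\ref{lem:stable} shows that this cell is balanced.

Now let $W$ be a balanced cell of depth less than $n$, and use the notation of~\eqref{eq:cell}. Asymptotic notation below refers to $q\to\infty$ and is uniform in $n$, $S$, $W$ and $\ell$.

An edge that meets $W$ but is not contained in $W$ has exactly one vertex in $W$. It remains an edge if that vertex is replaced by another vertex of the same block of $W$. Thus changing the conditional distributions on the blocks of $W$ does not change the total weight of such edges. By optimality, the conditional distributions on blocks $1,\dots,4$ minimize
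\begin{equation}\label{eq:objective}
        \sum_{i=1}^4z_i^3\phi_i+24z_3z_4m_3m_4(z_1s_1+z_2s_2).
\end{equation}
As $W$ is balanced, the ratio of any two of $z_1,\dots,z_4$ is at most $21/19$.

We first show that the marked vertices keep their weight. Compare~\eqref{eq:objective} with its value for flat vectors on blocks $1,2$ and uniform vectors on blocks $3,4$. Since $\phi_1,\phi_2\ge0$, we obtain
\[
        z_3^3(\phi_3-k^{-2})+z_4^3(\phi_4-k^{-2})
        \le\frac{z_1^3+z_2^3}{q^2}+\frac{48z_3z_4(z_1+z_2)}{k^2q}.
\]
Both terms on the left are non-negative. By~\eqref{eq:scales}, for $i\in\{3,4\}$,
\[
        \phi_i\le k^{-2}+O(q^{-2})=k^{-2}+o(k^{-5/2}).
\]
Lemma~\ref{lem:identity} also gives $m_i^3\le\phi_i=o(1)$. Hence Lemma~\ref{lem:stable} applies to $T_k$, with $M$ consisting of the marked vertex, and gives $|km_i-1|\le1/20$.

Next keep the distributions on blocks $2,3,4$ fixed. The distribution on block $1$ minimizes $\phi_1+hs_1$, where
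\[
        h\coloneqq\frac{24z_3z_4m_3m_4}{z_1^2}=\Theta(k^{-2}).
\]
Comparing it with a flat vector and using~\eqref{eq:scales}, we get
\begin{equation}\label{eq:child}
        \phi_1+hs_1\le q^{-2}+\frac{2h}q=q^{-2}+o(q^{-5/2}).
\end{equation}
Block $1$ is itself a cell; let $\bz'$ be its vector of normalized block weights. By~\eqref{eq:child}, we have $z_1'+z_2'=s_1=O(k^2/q^2)=o(1)$. Applying~\eqref{eq:cell} and~\eqref{eq:blocks} to this cell, we also get $(z_i')^3\le k^2\phi_1=o(1)$ for $i\in\{3,4,5\}$, and
\[
        \sum_{i\ge6}(z_i')^3+3R_{T_q}(\bz')\le\phi_1\le q^{-2}+o(q^{-5/2}).
\]
By Lemma~\ref{lem:stable}, block $1$ is balanced. The same argument applies to block $2$.
\end{proof}

\subsection{Filling an interval}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Write $\lambda_n(S)\coloneqq\lambda(G_n(S))$, and let $E_j$ be the set of the $2^j$ optional triples of depth $j$. Put
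\[
        U_j\coloneqq\frac29\left(\frac{(21/20)^{j+1}}{\ell q^j}\right)^3,
        \qquad
        L_j\coloneqq2^j\cdot\frac29\left(\frac{(19/20)^{j+1}}{\ell q^j}\right)^3 .
\]
Then $U_j\to0$. Since $2(19/21)^3>1$, there is $j_0$ such that $L_{j+1}\ge U_j$ for all $j\ge j_0$.

\begin{claim}\label{cl:steps}
Let $0\le j\le n$. If $f\in E_j$, then $\lambda_n(S\cup\{f\})\le\lambda_n(S)+U_j$. If $S\cap E_j=\emptyset$, then $\lambda_n(S\cup E_j)\ge\lambda_n(S)+L_j$.
\end{claim}

\begin{proof}
By Proposition~\ref{prop:balanced}, whichever optional triples are present, an optimal vector gives the vertices of each triple in $E_j$ a total weight between $(19/20)^{j+1}/(\ell q^j)$ and $(21/20)^{j+1}/(\ell q^j)$.

For the first statement, take an optimal vector of $G_n(S\cup\{f\})$. By AM--GM, the edge $f$ contributes at most $U_j$. For the second, take an optimal vector of $G_n(S)$ and equalize the three weights within each triple of $E_j$. These three vertices have the same link and no two of them share an edge, so the value does not change. Adding $E_j$ then increases the value by at least $L_j$.
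\end{proof}

\begin{claim}\label{cl:greedy}
Let $n>j_0$ and $\lambda(G_n)\le\theta<\lambda(G_n)+L_{j_0}$. Then $\theta-U_n<\lambda_n(S)\le\theta$ for some $S$.
\end{claim}

\begin{proof}
Start with $G_n$ and examine the triples in $E_{j_0}\cup\dots\cup E_n$ in order of non-decreasing depth. Add a triple if the Lagrangian stays at most $\theta$, and reject it otherwise. Some triple is rejected, because $\lambda_n(E_{j_0})>\theta$ by Claim~\ref{cl:steps}.

Let the last rejected triple have depth $j$, and let $S$ be the set of triples added before it. By Claim~\ref{cl:steps}, we have $\theta-U_j<\lambda_n(S)\le\theta$. If $j<n$, then all of $E_{j+1}$ is added later, so
\[
        \theta\ge\lambda_n(S\cup E_{j+1})\ge\lambda_n(S)+L_{j+1}>\theta .
\]
This is impossible, and hence $j=n$.
\end{proof}

Pass to a subsequence along which $\lambda(G_n)$ converges, say to $a$. By Claim~\ref{cl:greedy}, every point of $[a,a+L_{j_0})$ is a limit of Lagrangians that are at most $1/4$. Hence there are $0<\eta_1<\eta_2$ such that every point of $[\eta_1,\eta_2]$ is a limit of numbers $1-4\lambda(H)\ge0$.

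It remains to move this interval towards $1/4$. Let $N\ge3$ be odd, and let $T$ be a regular tournament on $[N]$, so that $T\one=0$. Given $H$ with $\lambda(H)\le1/4$, let $H'\coloneqq T[H,\dots,H]$. The uniform vector minimizes both $\sum_iz_i^3$ and $R_T(\bz)$, so Lemma~\ref{lem:identity} gives
\[
        1-4\lambda(H')=\frac{1-4\lambda(H)}{N^2}.
\]
Thus every point of $[\eta_1/N^2,\eta_2/N^2]$ is a limit of numbers $1-4\lambda(H')$. For large odd $N$, the intervals belonging to $N$ and $N+2$ overlap. Their union therefore contains $(0,4\varepsilon]$ for some $\varepsilon>0$. So every point of $[1/4-\varepsilon,1/4]$ is a limit of Lagrangians of $3$-graphs, and Theorem~\ref{thm:closure} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:four}}\label{sec:four}

Fix $n\ge4$, and take four disjoint sets
\[
        A=\{a_0,a_1,a_2\},\qquad B=\{b_0,b_1,b_2\},\qquad
        C=\{c_i\colon i\in\mathbb Z_n\},\qquad D=\{d_i\colon i\in\mathbb Z_n\}.
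\]
Put $X\coloneqq A\cup D$ and $Y\coloneqq B\cup C$. Let $\mathcal P$ be the set of pairs with one vertex in $A$ and one in $D$, and let $\mathcal Q$ be the set of pairs with one vertex in $B$ and one in $C$. We assign a set $S_e\subseteq Y$ to each $e\in\mathcal P$, and a set $S_f\subseteq X$ to each $f\in\mathcal Q$, by
\begin{align*}
        S_{a_1d_i}=S_{a_2d_i}&\coloneqq B\cup\{c_i\},
        &S_{a_0d_i}&\coloneqq\{b_0,c_i,c_{i+1}\},\\
        S_{b_0c_i}=S_{b_2c_i}&\coloneqq A,
        &S_{b_1c_i}&\coloneqq\{a_0,d_i\}.
\end{align*}
A set \emph{splits} a pair if it contains exactly one vertex of the pair. For arbitrary pairs $e\subseteq X$ and $f\subseteq Y$, define
\begin{equation}\label{eq:mult}
        \chi(e,f)\coloneqq
        \one[e\in\mathcal P,\ S_e\text{ splits }f]
        +\one[f\in\mathcal Q,\ S_f\text{ splits }e]
        -\one[e\in\mathcal P,\ f\in\mathcal Q].
\end{equation}

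\begin{lemma}\label{lem:simple}
We have $\chi(e,f)\in\{0,1\}$ for all $e$ and $f$.
\end{lemma}

\begin{proof}
This is clear unless $e\in\mathcal P$ and $f\in\mathcal Q$. In that case we must show that $S_e$ splits $f$ or $S_f$ splits $e$. Suppose that $S_f$ does not split $e$. Since $A$ splits every pair in $\mathcal P$, we have $f=b_1c_i$ for some $i$. Then either $e=a_0d_i$, or $e\in\{a_1d_j,a_2d_j\}$ with $j\ne i$. In the first case $S_e\cap f=\{c_i\}$, and in the second $S_e\cap f=\{b_1\}$.
\end{proof}

Let $K_n$ be the $4$-graph on $X\cup Y$ whose edges are the sets $e\cup f$ with $\chi(e,f)=1$. The set $a_1a_2b_1b_2$ is not an edge of $K_n$. Let $K_n^+$ be obtained by adding it.

From now on, the name of a vertex also denotes its weight, and $A,B,C,D,X,Y$ also denote the total weights of these sets. Put
\[
        u\coloneqq a_1+a_2,\qquad v\coloneqq b_1+b_2,\qquad
        \alpha\coloneqq\frac{A-D}2,\qquad\beta\coloneqq\frac{B-C}2 .
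\]

\begin{lemma}\label{lem:sos}
For all non-negative weights $\bx$,
\[
        \frac1{24}\,p_{K_n^+}(\bx)=\frac{X^2Y^2}{16}-\Sigma+a_1a_2b_1b_2,
\]
where
\begin{align*}
        \Sigma\coloneqq\alpha^2\beta^2
        &+\sum_id_i\Big(u(\beta+c_i)^2+a_0(\beta+c_i+c_{i+1}-v)^2\Big)\\
        &+\sum_ic_i\Big((b_0+b_2)\alpha^2+b_1(\alpha-u+d_i)^2\Big).
\end{align*}
\end{lemma}

\begin{proof}
The weight of a pair is the product of the weights of its vertices. If a subset of $Y$ has total weight $Y/2+y$, then the pairs in $Y$ that it splits have total weight $Y^2/4-y^2$. The same holds in $X$. For the sets
\[
        B\cup\{c_i\},\qquad\{b_0,c_i,c_{i+1}\},\qquad A,\qquad\{a_0,d_i\},
\]
the values of $y$ are $\beta+c_i$, $\ \beta+c_i+c_{i+1}-v$, $\ \alpha$ and $\alpha-u+d_i$, respectively. Multiply~\eqref{eq:mult} by the weights of $e$ and $f$, and sum over all $e$ and $f$. By Lemma~\ref{lem:simple}, this gives
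\[
        \frac1{24}\,p_{K_n}(\bx)=AD\,\frac{Y^2}4+BC\,\frac{X^2}4-ABCD-\big(\Sigma-\alpha^2\beta^2\big).
\]
Since $AD=X^2/4-\alpha^2$ and $BC=Y^2/4-\beta^2$, the first three terms on the right sum to $X^2Y^2/16-\alpha^2\beta^2$. The added edge contributes $a_1a_2b_1b_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
We show that $\lambda(K_n^+)$ tends to $3/32$ from above.

\begin{claim}\label{cl:above}
We have $\lambda(K_n^+)>3/32$.
\end{claim}

\begin{proof}
Let $u=\frac1{4n}$ and $v=\frac1{4(n-1)}$, and use the weights
\[
        a_1=a_2=\frac u2,\quad a_0=(n-1)u,\quad d_i=u,
        \qquad
        b_1=b_2=\frac v2,\quad b_0=(n-3)v,\quad c_i=v .
\]
Then $X=Y=1/2$, $\alpha=0$ and $\beta=-v$, so every term of $\Sigma$ vanishes. Lemma~\ref{lem:sos} gives $\lambda(K_n^+)\ge\frac3{32}+\frac32u^2v^2$.
\end{proof}

\begin{claim}\label{cl:broken}
If the weights are non-negative with sum at most $1$, and some vertex of $C\cup D$ has weight zero, then $p_{K_n^+}(\bx)\le3/32$.
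\end{claim}

\begin{proof}
We have $X^2Y^2/16\le1/256$. By Lemma~\ref{lem:sos}, it therefore suffices to show that $\Sigma\ge a_1a_2b_1b_2$. This is trivial if $uv=0$. Both sides are homogeneous of degree two in the weights on $X$, and also in the weights on $Y$. So we may drop the condition on the total weight and assume that $u=v=1$.

Now $a_1a_2\le1/4$ and $4b_1b_2\le1$. Since $b_1+b_2=1$, the Cauchy--Schwarz inequality gives
\[
        b_2\alpha^2+b_1(\alpha-1+d_i)^2\ge b_1b_2\big(|\alpha|+|\alpha-1+d_i|\big)^2 .
\]
Moreover, $\alpha=(1+a_0-D)/2$ and $\beta\ge(1-C)/2$. Hence Proposition~\ref{prop:cycle} applies with $t=a_0$. Comparing $\Sigma$ with $\Psi$ term by term, we obtain
\[
        \Sigma\ge b_1b_2\Psi\ge\frac{b_1b_2}4\ge a_1a_2b_1b_2 .\qedhere
\]
\end{proof}

In an optimal vector of $K_n^+$, some vertex of $C\cup D$ has weight $w\le1/(2n)$. The edges containing it contribute at most $24\cdot w/6\le2/n$. Replacing its weight by zero and using Claims~\ref{cl:above} and~\ref{cl:broken}, we obtain
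\[
        \frac3{32}<\lambda(K_n^+)\le\frac3{32}+\frac2n .
\]
By Theorem~\ref{thm:closure}, each $\lambda(K_n^+)$ lies in $\Pi^{(4)}_\infty$, so $3/32$ is a non-jump. All smaller numbers are jumps by the theorem of Erd\H{o}s~\cite{Erdos}.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

A decreasing limit of non-jumps is a non-jump, so for every $r\ge3$ there is a smallest non-jump $\alpha_r$. By Theorems~\ref{thm:three} and~\ref{thm:four}, together with~\cite{Erdos,Gu},
\[
        \frac29\le\alpha_3<\frac14,
        \qquad\qquad
        \alpha_r=\frac{r!}{r^r}\quad\text{for all }r\ge4 .
\]

Neither construction decides whether $\alpha_3=2/9$. The $3$-graphs of Section~\ref{sec:three} contain $\cyc(T_k)$, whose Lagrangian is $(1-k^{-2})/4$, so they only give values close to $1/4$. We have not computed an explicit $\varepsilon$. More generally, substituting an edge for one vertex of an edge already gives Lagrangian at least $2/9+2/243$, so substitution cannot approach $2/9$. The construction of Section~\ref{sec:four} uses two vertices of an edge to select a bipartition and the other two to cross it, and it lets the two pairs exchange these roles. We have not found a $3$-uniform substitute for this symmetry.

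\appendix
\section*{Auxiliary proofs}

\begin{proof}[Proof of Lemma~\ref{lem:identity}]
For distinct $i,j,k$, the sum $T_{ij}T_{ik}+T_{ji}T_{jk}+T_{ki}T_{kj}$ equals $-3$ if the triangle $ijk$ is cyclic, and $1$ otherwise. Expanding the squares in $R_T$ therefore gives
\[
        R_T(\bz)=\sum_{i\ne j}z_iz_j^2+2\sum_{i<j<k}z_iz_jz_k-8\sum_{ijk\in\cyc(T)}z_iz_jz_k .
\]
Hence $\sum_iz_i^3+3R_T(\bz)=\big(\sum_iz_i\big)^3-4p_{\cyc(T)}(\bz)=\phi_{\cyc(T)}(\bz)$, and $\sum_iz_i^3\ge N^{-2}$ by convexity. The general formula follows because $p_H(\bx)=p_{\cyc(T)}(\bz)+\sum_iz_i^3\,p_{H_i}(\bx^i)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
We have $(1-x)_+^2\ge(1-2x)(1-y)_+^2$. Indeed, for $x\ge1/2$ the right side is not positive, and for $x<1/2$ it is at most $1-2x\le(1-x)^2$. Therefore
\[
        \psi(x)-\psi(y)=\frac{(1-y)_+^2-(1-x)_+^2}2\le x(1-y)_+^2\le x(1-y)^2 .\qedhere
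\]
\end{proof}

\end{document}
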